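\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,right=1in,top=1.2in,bottom=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\map}{\mathfrak{m}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Spin-glass ground states of weighted cubic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We solve the Edwards--Anderson spin glass at zero temperature on random planar triangulations with two-sided exponential couplings.
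Its ground state is a minimal matching in the dual weighted cubic map.
We show that the generating function of the mean length of such matchings is, in every genus, a squared Wasserstein distance between two matrix models.
In the planar case this yields the exact ground-state energy per spin and the exact law of the domain-wall energy of an annulus.
The latter is of order $\ell^{-1/6}$ for boundaries of length $\ell$, which determines the stiffness exponent.
\end{abstract}
\maketitle

\section{Introduction}

Many problems of two-dimensional statistical mechanics become easier when the lattice is replaced by a random planar map, a classical example being the Ising model in a magnetic field \cite{Kaz}.
Ambj\o rn and Budd \cite{AB} found that this can happen even in the presence of quenched disorder.
They gave the edges of a random cubic map independent exponential lengths and computed the joint law of the distances between two or three points, a problem that is wide open for first passage percolation on the square lattice.
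Curien and Le Gall \cite{CLG19} then proved that these \emph{weighted cubic maps} converge to the Brownian map.

An observable that extends the distance to any even number of points is the length of their minimal perfect matching.
When the points form a random subset of the vertices, finding this matching amounts to finding the ground state of the Edwards--Anderson spin glass \cite{EA} on the dual triangulation \cite{BMRU,Bar}.
Two numbers are central to the theory of that model.
One is the ground-state energy per spin.
The other is the \emph{stiffness exponent}, which describes how the energy of a domain wall, induced by a change from periodic to antiperiodic boundary conditions, scales with the size of the system \cite{BM,McM,FH}.
Its negativity is the standard explanation for the absence of a spin-glass phase at positive temperature in two dimensions.

As far as we know, neither number has been determined exactly for any two-dimensional spin glass.
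On the square lattice simulations give the exponent $-0.2793(3)$ \cite{KW}, while rigorous work has concentrated on qualitative properties and bounds, see for instance \cite{Cha}.
Frustrated models on random planar graphs were studied numerically in \cite{WJ}.
The known exact solutions of random matching problems are of mean-field type \cite{MP,Ald,Was}.

In this paper we determine both numbers on random triangulations, for couplings with density $\frac12e^{-|J|}$.
All averages are quenched: the map and the couplings are sampled first, and the energy is minimized afterwards.
The expected ground-state energy per triangle converges to
\[
-\frac{3^{1/4}}{3\pi}\int_0^\pi\frac{(5-2\cos\theta)\sin^5\theta}{\sin\psi}\,\rmd\theta\approx-0.899,
\quad\text{where}\quad
\psi-\sin\psi\cos\psi=\theta-\sin\theta\cos\theta-\tfrac23\sin^3\theta
\]
(Theorem \ref{thm:energy}).
On a critical annulus with two boundaries of length $\ell$, the domain-wall energy $\Delta E$ satisfies
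\[
\E[(\Delta E)^2]\sim K\,\ell^{-1/3}
\]
with an explicit constant $K$ (Theorem \ref{thm:stiff}).
Such an annulus typically has area of order $\ell^2$ and diameter of order $\ell^{1/2}$, so the stiffness exponent is $-1/12$ with respect to the area and $-1/3$ with respect to the graph distance.

Both results follow from identities that hold for any genus, any vertex weights and any number of matched points.
The certificates of optimality that we use are Edmonds' nested blossoms \cite{Edm,EJ}, in a form closely related to the potentials of Seb\H{o} \cite{Seb}.
The new observation is that, for exponential lengths, the generating function of blossoms solves a Monge--Amp\`ere equation, namely the one satisfied by Brenier's optimal transport map \cite{Bre} between two matrix models.
In the planar limit this map becomes the monotone rearrangement of eigenvalues, as in the free monotone transport of \cite{GS}, and can be written down.

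Section \ref{sec:def} introduces the model and the generating functions.
In Section \ref{sec:blossom} we decompose weighted graphs into blossoms and derive the Monge--Amp\`ere equation.
It is used in Section \ref{sec:mean} to compute the mean length of the minimal matching, and in Section \ref{sec:defect} to compute the moments of the domain-wall energy.
Section \ref{sec:planar} makes these formulas explicit for planar cubic maps, and Section \ref{sec:large} deals with their asymptotics.

\section{Frustrated weighted maps}\label{sec:def}

\subsection{Joins and ground states}
Let $G$ be a finite connected graph, with loops and multiple edges allowed.
Its edges have independent exponential lengths $L(e)$ of mean one, and we identify $G$ with the corresponding metric space.
For a set $A$ of edges, let $\partial A$ be the set of vertices that have odd degree in $A$.
If $\partial A=T$ we call $A$ a \emph{$T$-join}, and for $|T|$ even we set
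\[
\tau(T):=\min\Big\{\sum_{e\in A}L(e):\partial A=T\Big\}.
\]
This is the length of the minimal perfect matching of $T$ \cite{EJ}, so $\tau(\{v_1,v_2\})$ is the geodesic distance.
Points in the interior of an edge may be included in $T$ by turning them into bivalent vertices.
We write $\oplus$ for the symmetric difference.

Now let $\map$ be a planar map.
Put a spin $\sigma_f=\pm1$ on each face, that is, on each vertex of the dual map, and let
\[
E_0(\map):=\min_\sigma\Big(-\sum_eJ_e\,\sigma_{e^+}\sigma_{e^-}\Big).
\]
Here $e^\pm$ are the faces on either side of $e$, and the $J_e$ are independent with density $\frac12e^{-|J|}$.
The lengths are $L(e)=|J_e|$, and the \emph{frustrated} vertices are those in $T:=\partial\{e:J_e<0\}$.
The following fact is classical \cite{BMRU,Bar}.

\begin{lemma}\label{lem:gs}
The set $T$ is uniform among the even sets of vertices and independent of $L$, and $E_0=2\tau(T)-\sum_eL(e)$.
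\end{lemma}
\begin{proof}
The set of negative edges is uniform and independent of $L$, and $\partial$ maps it linearly onto the even sets of vertices.
The edges with $J_e\sigma_{e^+}\sigma_{e^-}<0$ form the symmetric difference of the negative edges and the interface of $\sigma$.
On the sphere the interfaces are exactly the $\emptyset$-joins, so these sets of unsatisfied edges are exactly the $T$-joins.
\end{proof}

Suppose that $\map$ has two marked vertices $v_1,v_2$, so that its dual is an annulus with free boundaries.
Antiperiodic boundary conditions are obtained by reversing the sign of the couplings along a path from $v_1$ to $v_2$.
This changes the ground-state energy by
\begin{equation}\label{eq:Delta}
\Delta E=2\Delta,\qquad\Delta:=\tau(T\oplus\{v_1,v_2\})-\tau(T).
\end{equation}

We use two of the ensembles of \cite{AB}.
In the first, $\map$ is a cubic planar map with $n$ vertices, chosen with probability proportional to $1/|\aut(\map)|$.
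Its dual is a uniform rooted triangulation with the root forgotten.
In the second, $v_1$ and $v_2$ have degree $\ell$ and each has a distinguished half-edge, all other vertices are cubic, and each cubic vertex has weight $t$.
The total weight of these annuli is denoted by $W_\ell$.
The critical value of $t$ is $t_*=(12\sqrt3)^{-1/2}$.

\subsection{Generating functions}\label{sec:gf}
Until Section \ref{sec:planar} the embedding plays no role, and we work with general Feynman graphs.
Let $\V$ be a Euclidean space and $I$ a finite set of vertices.
Each $i\in I$ has $d_i\geq1$ labelled half-edges and two $d_i$-linear forms on $\V$, whose restrictions to the diagonal are polynomials $P_i^0$ and $P_i^1$.
It also has a variable $\epsilon_i$, and these variables commute and satisfy $\epsilon_i^2=0$.

A graph $G$ on $S\subset I$ is a pairing of the half-edges of $S$.
Given $T\subset S$, place the second form at the vertices of $T$ and the first form at the others.
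The weight $w(G,T)$ is $\prod_{i\in S}\epsilon_i$ times the contraction of these forms along the edges.
Sums over $(G,T)$ always run over connected graphs on nonempty subsets of $I$.
Define
\[
V_\pm:=\sum_{i\in I}\epsilon_i\,(P_i^0\pm P_i^1),\qquad
\mu_\pm(\rmd x):=\cZ_\pm^{-1}\,e^{-|x|^2/2+V_\pm(x)}\,\rmd x,
\]
where $\rmd x$ gives $e^{-|x|^2/2}$ unit mass and $\cZ_\pm$ normalizes $\mu_\pm$.
By Wick's formula,
\begin{equation}\label{eq:wick}
\log\cZ_\pm=\sum_{G,T}(\pm1)^{|T|}\,w(G,T).
\end{equation}

Since the $\epsilon_i$ are nilpotent, all functions below are polynomials on $\V$, possibly multiplied by the Gaussian, and no question of convergence arises.
Ordinary formal power series in a coupling $t$ are recovered by giving many vertices the same forms and putting $t=\sum\epsilon_i$.

\section{Weighted graphs from blossoms}\label{sec:blossom}

It is convenient to start with sets $T$ of \emph{odd} size.
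For such a set we define the \emph{potential}
\[
\pi(x):=\tau(T\oplus\{x\}),\qquad x\in G.
\]
We will build $G$ by sweeping through the level sets of $\pi$ from below.

Consider connected graphs in which some half-edges, called \emph{legs}, are left unpaired.
Legs have a length, and the free end of a leg is its \emph{tip}.
\emph{Blossoms} are such graphs, defined recursively by means of two moves.
\begin{enumerate}
\item[(V)] Take $m\geq0$ disjoint open blossoms and a further vertex $i$, where $m$ is odd if $i\notin T$ and even if $i\in T$.
Attach one tip of each blossom to $i$, using $m$ distinct half-edges of $i$.
The remaining half-edges of $i$ become legs of length zero.
\item[(C)] Take an odd number $k\geq1$ of disjoint open blossoms and choose two tips of each.
Glue these tips in pairs so as to form a single ring through all $k$ blossoms.
\end{enumerate}
If the result of a move has no legs, it is a \emph{closed} blossom.
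Otherwise we let all its legs \emph{grow} by a common length $r>0$, and the result is an \emph{open} blossom.

A blossom includes the record of its construction.
Its \emph{type} is this record with the growth lengths forgotten.
Let $\|B\|$ be the sum of all growth lengths used to construct $B$.
The \emph{depth} $h(x)$ of a point $x\in B$ is the total growth undergone, after the creation of $x$, by the blossoms that contain $x$.
Tips have depth zero, and so do the points at which the last move of a closed blossom takes place.

\begin{lemma}\label{lem:cert}
A blossom $B$ contains an odd number of vertices of $T$, and its potential is $\pi(x)=\|B\|-h(x)$.
\end{lemma}
\begin{proof}
The parity statement follows by induction.
We construct a $(T\oplus\{x\})$-join of length $\|B\|-h(x)$, also by induction, and call it the join to $x$.

During growth we keep the join if $x$ is an old point.
If $x$ is new, we take the join to the old tip and prolong it up to $x$.
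In a move (V), we use in each input the join to the attached tip, except that in the input containing $x$, if $x\neq i$, we use the join to $x$.
The condition on $m$ gives $i$ the correct parity in both cases.
In a move (C), we use the join to $x$ in an input containing $x$.
The other $k-1$ inputs are grouped into consecutive pairs along the ring, and in both members of a pair we use the join to their common tip.
The length is the required one in every case.

For the lower bound, consider any instant during the growth of a blossom $B'$ in the construction of $B$.
The tips of $B'$ at that instant form a cut of $B$ that encloses an odd number of vertices of $T$.
Every $(T\oplus\{x\})$-join contains a point of this cut unless the cut encloses $x$.
These cuts are disjoint and advance at unit speed.
Their total measure is $\|B\|$, and those enclosing $x$ have measure $h(x)$.
\end{proof}

\begin{lemma}\label{lem:cone}
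Fix $(G,T)$ and a type of closed blossom with graph $G$ that uses $c$ moves \textup{(C)}.
The linear map from growth lengths to edge lengths is square and has determinant $\pm2^c$.
The resulting cones in $\R_+^{E(G)}$ are disjoint for distinct types.
\end{lemma}
\begin{proof}
Each open blossom in the construction has one growth length and is an input of exactly one move.
Each move completes as many edges as it has inputs.
The lengths of these edges depend only on the growth lengths of its inputs and of the inputs of earlier moves, so the matrix is block triangular.
The block of a move (V) is the identity.
The block of a move (C) is $(r_j)\mapsto(r_j+r_{j+1})$ on a ring of odd length, which has determinant $2$, also when $k=1$.

By Lemma \ref{lem:cert} the edge lengths determine $h=\max\pi-\pi$, and $h$ determines the construction as follows.
The last move takes place on $\{h=0\}$, and its inputs are the components of $\{h>0\}$.
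The last growth length of an input is the smallest depth of one of its vertices or gluing points.
The gluing points are recognized as the local minima of $h$ inside edges.
We may therefore undo the growth and continue recursively.
\end{proof}

Let $\eta$ and $s_i$, $i\in I$, be formal variables.
To a type of blossom on $S\subset I$, with $c$ moves (C), we assign the weight
\[
2^c\,w\int\prod\rmd r\;\exp\Big(-\text{total length}-\eta\|B\|-\sum_{i\in S}s_ih(i)\Big).
\]
Here $w$ is defined as in Section \ref{sec:gf}, with a vector $y\in\V$ inserted at every leg.
Let $\cO(y)$ and $C$ be the sums of these weights over all open and all closed types respectively, and over the choice of $T\cap S$.
Put
\[
\cD:=\eta+\sum_is_i\,\epsilon_i\partial_{\epsilon_i},\qquad
X:=y+\nabla\cO,\qquad Z:=y-\nabla\cO,\qquad M:=\nabla^2\cO,
\]
and
\[
m_+:=e^{-|X|^2/2+V_+(X)}\det(1+M),\qquad m_-:=e^{-|Z|^2/2+V_-(Z)}\det(1-M).
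\]

\begin{lemma}\label{lem:MA}
The generating functions of blossoms satisfy
\begin{equation}\label{eq:MA}
\log m_+-\log m_-=2C+2\cD\cO .
\end{equation}
\end{lemma}
\begin{proof}
Choosing a tip of an open blossom corresponds to taking $\nabla\cO$, and disjointness is enforced by $\epsilon_i^2=0$.
The moves (V) are therefore generated by the terms of $\epsilon_iP_i^0(y+\nabla\cO)$ of odd order in $\nabla\cO$ and the terms of $\epsilon_iP_i^1(y+\nabla\cO)$ of even order.
Their sum over $i$ is $\frac12(V_+(X)-V_-(Z))$.

The trace of $M^k$ counts each ring of $k$ blossoms $2k$ times.
Including their factor $2$, the moves (C) are generated by
\[
\sum_{k\text{ odd}}\frac1k\Tr_\V M^k=\frac12\log\frac{\det(1+M)}{\det(1-M)}.
\]

The terms without legs in the sum of these two expressions make up $C$.
For a term on $S$ with $d\geq1$ legs, integrating over the growth divides it by $d+\eta+\sum_{i\in S}s_i$.
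The sum of the two expressions thus equals $C+y\cdot\nabla\cO+\cD\cO$.
It remains to note that $y\cdot\nabla\cO=\frac14(|X|^2-|Z|^2)$.
\end{proof}

The change of variables formula applies to $y\mapsto X$.
Indeed, if $f$ is a polynomial times the Gaussian, the $\lambda$-derivative of $f(y+\lambda\nabla\cO)\det(1+\lambda M)$ is a divergence.
The same holds for $Z$, so for all polynomials $f$,
\begin{equation}\label{eq:change}
\int f(X)\,m_+\,\rmd y=\cZ_+\,\mu_+(f),\qquad\int f(Z)\,m_-\,\rmd y=\cZ_-\,\mu_-(f).
\end{equation}
Writing $\langle\cdot\rangle_-$ for the mean under $m_-\rmd y/\cZ_-$, we deduce from (\ref{eq:MA}) that
\begin{equation}\label{eq:master}
\log\cZ_+-\log\cZ_-=2C+\log\big\langle e^{2\cD\cO}\big\rangle_- .
\end{equation}

\begin{proposition}\label{prop:C}
If $|T|$ is odd, then for almost every $L$ the weighted graph is a closed blossom in exactly one way. Moreover,
\begin{equation}\label{eq:C}
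C=\sum_{G,\ |T|\text{ odd}}w(G,T)\;\E\exp\Big(-\eta\max\pi-\sum_{i\in G}s_i\big(\max\pi-\pi(i)\big)\Big).
\end{equation}
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:cert} and \ref{lem:cone}, (\ref{eq:C}) holds if each expectation is restricted to the union of the cones of $(G,T)$.
It suffices to show that this union has probability one.
Take $\V=\R$ and $P_i^0=P_i^1=x^{d_i}$, so that all contractions equal one, and set $\eta=s_i=0$.
Then (\ref{eq:master}) and (\ref{eq:wick}) give $C=\sum_{G,\,|T|\text{ odd}}w(G,T)$.
Comparing coefficients, we find that a finite sum of probabilities equals the number of its terms.
Hence each of them is one.
\end{proof}

\section{Mean length of the minimal matching}\label{sec:mean}

Set $\eta=s_i=0$.
Then $m_+/\cZ_+=m_-/\cZ_-$, and we write $\langle\cdot\rangle$ and $\Cov$ for the mean and covariance under this density.
By (\ref{eq:change}), $X$ has law $\mu_+$ and $Z$ has law $\mu_-$.
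The Jacobian $(1+M)(1-M)^{-1}$ of $Z\mapsto X$ is symmetric, so this map is a gradient.
It is the formal version of Brenier's map, and $\langle|X-Z|^2\rangle$ is the formal squared Wasserstein distance between $\mu_+$ and $\mu_-$.

Note that (\ref{eq:MA}) and $\cO(0)=0$ determine $\cO$ without reference to blossoms.
At each order in $\epsilon$ one has to invert the Ornstein--Uhlenbeck operator $\Tr_\V\nabla^2-y\cdot\nabla$, which is bijective on polynomials modulo constants.

\begin{theorem}\label{thm:W2}
For arbitrary vertex weights,
\begin{equation}\label{eq:W2}
\sum_{G,\ |T|\text{ even}}w(G,T)\,\E[\tau(T)]=\frac18\big\langle|X-Z|^2\big\rangle .
\end{equation}
\end{theorem}
\begin{proof}
Both sides vanish when all $\epsilon_i=0$, so it is enough to compare the coefficients of $\epsilon_i$ for a fixed $i$.
A prime will refer to the system in which $P_i^0$ and $P_i^1$ are exchanged.
The series $\cO_0:=\cO|_{\epsilon_i=0}$ is the same in both systems.

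In the primed system take $s_i=-\eta$ and all other $s_j=0$.
By (\ref{eq:C}), the terms of $C'$ that contain $\epsilon_i$ are $w(G,T)\,\E[e^{-\eta\tau(T)}]$, summed over $G\ni i$ and even $T$.
Furthermore $\cD\cO'=\eta\,\cO'|_{\epsilon_i=0}$, so differentiating (\ref{eq:master}) at $\eta=0$ gives $\partial_\eta C'=-\langle\cO_0\rangle'$.
Hence the left-hand side of (\ref{eq:W2}) has the same coefficient of $\epsilon_i$ as $\langle\cO_0\rangle'$.

Define polynomials $U_\pm$ by $U_\pm(y\pm\nabla\cO_0)=\cO_0\pm\frac12|\nabla\cO_0|^2$.
The chain rule gives $(\nabla U_\pm)(y\pm\nabla\cO_0)=\nabla\cO_0$.
Since $\epsilon_i^2=0$, it follows that in either system
\[
U_+(X)=\cO_0+\tfrac12|\nabla\cO|^2,\qquad U_-(Z)=\cO_0-\tfrac12|\nabla\cO|^2 .
\]
Therefore
\[
2\langle\cO_0\rangle'=\mu_+'(U_+)+\mu_-'(U_-),\qquad
\langle|\nabla\cO|^2\rangle=\mu_+(U_+)-\mu_-(U_-).
\]
Now $\mu_+'=\mu_+$, while $\mu_-'$ is obtained from $\mu_-$ by $\epsilon_i\to-\epsilon_i$.
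The two right-hand sides thus have the same coefficient of $\epsilon_i$.
Finally, $\frac12|\nabla\cO|^2=\frac18|X-Z|^2$.
\end{proof}

As a test, take $\V=\R$ and $V_\pm=\pm\lambda x^2/2$.
The graphs are cycles with all vertices frustrated, and the cycle of length $2k$ has weight $\lambda^{2k}/(4k)$.
The right-hand side of (\ref{eq:W2}) is $\frac18\big((1-\lambda)^{-1/2}-(1+\lambda)^{-1/2}\big)^2$, which gives
\[
\E[\tau]=k\Big(1-4^{-k}\binom{2k}{k}\Big).
\]
This is indeed the mean of the smaller of two independent Gamma variables of shape $k$.

\section{Defect two-point function}\label{sec:defect}

For $\eta=s_i=0$, let $\cL f$ be the first variation of $\frac12(\log m_+-\log m_-)$ when $\cO$ is varied in the direction of a polynomial $f$.
It reduces to the Ornstein--Uhlenbeck operator at $\epsilon=0$, so it is invertible modulo constants.
Let $\nabla_X=(1+M)^{-1}\nabla$ and $\nab_Z=(1-M)^{-1}\nabla$ be the gradients in the coordinates $X$ and $Z$.
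The identities (\ref{eq:change}) hold for any nilpotent $\cO$, and varying them gives
\begin{equation}\label{eq:vary}
\langle g\,\delta\log m_+\rangle=-\langle\nabla_Xg\cdot\nabla f\rangle,\qquad
\langle g\,\delta\log m_-\rangle=\langle\nabla_Zg\cdot\nabla f\rangle
\end{equation}
for every polynomial $g$. Consequently
\begin{equation}\label{eq:dirichlet}
-\langle g\,\cL f\rangle=\langle\nabla g\cdot(1-M^2)^{-1}\nabla f\rangle
=\langle\nabla_Xg\cdot\nabla_Zf\rangle=\langle\nabla_Zg\cdot\nabla_Xf\rangle .
\end{equation}
In particular $\cL$ is symmetric.
It is the diffusion operator of the Hessian metric known from optimal transport \cite{Kol}.

\begin{theorem}\label{thm:defect}
Add two vertices $v_1,v_2$ with variables $\epsilon_1,\epsilon_2$ and $P_{v_j}^0=P_{v_j}^1=\frac12A_j$, and define $\Delta$ by (\ref{eq:Delta}).
Then for every $k\geq0$,
\[
2\,[\epsilon_1\epsilon_2]\sum_{G,\ |T|\text{ even}}w(G,T)\,\E[\Delta^{2k}]
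=(2k)!\,\Cov\big(\cL^{-k}A_1(X),\cL^{-k}A_2(X)\big),
\]
where the right-hand side refers to the system without $v_1$ and $v_2$.
\end{theorem}
\begin{proof}
Take $s_{v_1}=s$ and $s_{v_2}=-s$, and set $\eta$ and the other $s_i$ to zero.
For the odd set $T\oplus\{v_1\}$, which has the same weight as $T$, we have $\pi(v_2)-\pi(v_1)=\Delta$.
By (\ref{eq:C}), $[\epsilon_1\epsilon_2]C$ is therefore the coefficient of $\epsilon_1\epsilon_2$ in $\sum w(G,T)\E[e^{-s\Delta}]$, the sum being over even $T$.

Write $\cO=\cO_0+\epsilon_1a+\epsilon_2b+\epsilon_1\epsilon_2c$, so that $\cD\cO=s(\epsilon_1a-\epsilon_2b)$.
The new vertices add $\epsilon_1A_1+\epsilon_2A_2$ to $V_+$ and nothing to $V_-$.
To first order, (\ref{eq:MA}) then reads
\begin{equation}\label{eq:ab}
a=\tfrac12(s-\cL)^{-1}A_1(X),\qquad b=\tfrac12(-s-\cL)^{-1}A_2(X)
\end{equation}
modulo constants.
Using (\ref{eq:vary}) for the variation of $m_-$, the coefficient of $\epsilon_1\epsilon_2$ in (\ref{eq:master}) is
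\[
\Cov(A_1,A_2)=2[\epsilon_1\epsilon_2]C
+2s\,\langle\nabla_Za\cdot\nabla b-\nabla_Zb\cdot\nabla a\rangle-4s^2\Cov(a,b).
\]
The middle term vanishes because $M$ is symmetric.
Inserting (\ref{eq:ab}) and using the symmetry of $\cL$, we obtain
\[
2[\epsilon_1\epsilon_2]C=\Cov\big(A_1,(1+s^2(\cL^2-s^2)^{-1})A_2\big)
=\sum_{k\geq0}s^{2k}\Cov(\cL^{-k}A_1,\cL^{-k}A_2).\qedhere
\]
\end{proof}

\begin{remark}
If no other vertex can be frustrated, then $\cO_0=0$, $|\Delta|$ is the geodesic distance, and $\cL$ generates the Langevin dynamics of $\mu_+$.
Theorem \ref{thm:defect} then describes the two-point function of \cite{AB}.
In that case it expresses the identification of geodesic distance with stochastic time that goes back to \cite{IK,JR}.
\end{remark}

\section{Planar cubic maps}\label{sec:planar}

\subsection{The two matrix models}
Let $\V$ be the space of Hermitian $N\times N$ matrices with inner product $N\Tr xy$, and write $\tr=N^{-1}\Tr$.
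We use cubic vertices with coupling $t$ and $P^0=P^1=\frac16N\Tr x^3$, and we take $A_1=A_2=N\Tr x^\ell$.
The graphs are now maps, and a map of genus $\mathsf g$ carries a factor $N^{2-2\mathsf g}$.
The sum over even $T$ amounts to one half times the average over a uniform even $T$, as required by Lemma \ref{lem:gs}.
The measure $\mu_-$ is the Gaussian unitary ensemble, and $\mu_+$ is the cubic matrix model with $V_+=\frac t3N\Tr x^3$.

We recall the planar solution of the latter \cite{BIPZ,AJM}, see also \cite[Chapters 2 and 3]{Eyn}.
Parametrize $t\in[-t_*,t_*]$ by $\kappa\in[-1,1]$ through
\[
R=\sqrt{1+2\kappa^2},\qquad t=\frac{\kappa}{2R^{3/2}},\qquad\gamma=\frac{R-1}{\kappa},
\]
and for $\theta\in[0,\pi]$ let
\[
x=\sqrt R\,(\gamma+2\cos\theta),\qquad\rmd\omega=\frac2\pi\sin^2\theta\,(1-\kappa\cos\theta)\,\rmd\theta .
\]
If $P(x)=\sum_{j\geq0}\hat P_j\cos j\theta$, its \emph{conjugate} is $\widetilde P=\sum_j\hat P_j\sin j\theta$.
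For polynomials $P,Q$, and coefficientwise in $t$, the following hold under $\mu_+$ as $N\to\infty$.
The mean of $\tr P$ tends to $\int P(x)\rmd\omega$.
The covariance of $\Tr P$ and $\Tr Q$ tends to
\begin{equation}\label{eq:Gamma}
\Gamma_+(P,Q):=\frac14\sum_jj\,\hat P_j\hat Q_j=\frac1{2\pi}\int P'(x)\,\widetilde Q\,|\rmd x| .
\end{equation}
Joint cumulants of $k$ normalized traces are $O(N^{2-2k})$.
In particular, $W_\ell=\Gamma_+(x^\ell,x^\ell)$.

The same statements hold for $\mu_-$ with $\kappa=0$.
In that case we write $\psi$, $z=2\cos\psi$ and $\Gamma_-$ in place of $\theta$, $x$ and $\Gamma_+$.
We couple the two angles by equating their measures $\rmd\omega$, that is,
\begin{equation}\label{eq:kepler}
\psi-\sin\psi\cos\psi=\theta-\sin\theta\cos\theta-\tfrac23\kappa\sin^3\theta .
\end{equation}
We also need the measure and the kernel
\[
\rmd\nu:=\frac{|\rmd x||\rmd z|}{\pi^2\,\rmd\omega}=\frac{2\sqrt R}{\pi}\frac{\sin\theta}{\sin\psi}\,\rmd\theta,\qquad
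\mathsf G(\theta,\theta'):=\sum_{j\geq1}\frac{\sin j\theta\sin j\theta'}{j}
=\frac12\log\left|\frac{\sin\frac{\theta+\theta'}2}{\sin\frac{\theta-\theta'}2}\right| .
\]
Below, $\psi'$ denotes the angle corresponding to $\theta'$, and $c_1,c_2,\dots$ are absolute constants.

\begin{lemma}\label{lem:psi}
For $|\kappa|<1$, the map $\theta\mapsto\psi$ is an analytic diffeomorphism of $\R$ that depends analytically on $\kappa$, and $\psi-\theta$ is odd and $2\pi$-periodic.
For $\kappa\in[0,1]$ and $\theta,\theta'\in(0,\pi)$,
\[
\rmd\nu\leq c_1\theta^{-2/3}\rmd\theta,\qquad
0\leq\mathsf G(\theta,\theta'),\,\mathsf G(\psi,\psi')\leq c_1\log\frac{\theta+\theta'}{|\theta-\theta'|}.
\]
For $\kappa=1$ we have $\psi\sim(3/10)^{1/3}\theta^{5/3}$ as $\theta\to0$.
\end{lemma}
\begin{proof}
Equation (\ref{eq:kepler}) says that $\sin^2\psi\,\rmd\psi=\sin^2\theta\,(1-\kappa\cos\theta)\,\rmd\theta$.
For $|\kappa|<1$ both densities vanish only at multiples of $\pi$, and there to order exactly two.
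Near such a point we subtract the common value from both sides of (\ref{eq:kepler}) and take cube roots, after which the implicit function theorem applies.
The behaviour at $\kappa=1$ follows from $\psi^3/3\sim\theta^5/10$.

Put $\lambda(\theta)=(1-\kappa+\theta^2)^{1/3}$, so that $1-\kappa\cos\theta\asymp\lambda^3$.
Integrating from $0$ and from $\pi$ gives $\psi\asymp\lambda\theta$ and $\pi-\psi\asymp\pi-\theta$.
Hence $\sin\psi\asymp\lambda\sin\theta$, which bounds $\nu$, and $\rmd\psi/\rmd\theta\asymp\lambda$.
For $\theta'<\theta$ it follows that $\psi'/(\psi-\psi')\leq c_2\,\theta'/(\theta-\theta')$.
Since $(\sin u)/u$ decreases on $[0,\pi]$, we have $\mathsf G(\psi,\psi')\leq\frac12\log(1+2\psi'/(\psi-\psi'))$, and similarly for $\theta$.
The bounds on $\mathsf G$ follow.
\end{proof}

\subsection{Explicit expressions}
Let $\varphi_0$ be the conjugate of $x^\ell$, and for $k\geq1$ define
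\begin{equation}\label{eq:phi}
\varphi_k(\theta):=\int_0^\pi\mathsf G_k\,\varphi_{k-1}(\theta')\,\rmd\nu(\theta'),\qquad
\mathsf G_k:=\begin{cases}\mathsf G(\psi,\psi')&k\text{ odd},\\ \mathsf G(\theta,\theta')&k\text{ even}.\end{cases}
\end{equation}

\begin{theorem}\label{thm:planar}
Let $0<t\leq t_*$. Summing over cubic planar maps $\map$, with $n$ the number of vertices, we have
\begin{equation}\label{eq:G}
\cG(t):=-\sum_\map\frac{t^{n}\,\E[E_0(\map)]}{|\aut(\map)|}=\int xz\,\rmd\omega-1
=\frac{8\sqrt R}{3\pi}\int_0^\pi\sin^3\psi\,\sin\theta\,\rmd\theta-1 .
\end{equation}
For the random annulus with boundary lengths $\ell$ and every $k\geq1$,
\begin{equation}\label{eq:moments}
W_\ell\,\E[\Delta^{2k}]=\frac{(2k)!}{4}\int_0^\pi\varphi_{k-1}\,\varphi_k\,\rmd\nu .
\end{equation}
\end{theorem}
\begin{proof}
We first prove both identities as Taylor series in $t$.
By a \emph{trace polynomial} in a matrix we mean a power series in $t$ whose coefficients are polynomials in $N^{-2}$ and in the normalized traces of its powers.
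A blossom of genus $\mathsf g$ contributes $N^{2-2\mathsf g}\prod\tr y^{j}$, with one factor for each face, $j$ being the number of legs in that face.
So $N^{-2}\cO$ is a trace polynomial in $y$.
By (\ref{eq:ab}), the same is true modulo constants of
\[
a_k:=N^{-2}(-\cL)^{-k}A_1(X).
\]
It follows that each of $y,X,Z$ is, order by order in $t$, a polynomial in any one of the others with trace polynomials as coefficients.

Express $X$ in terms of $Z$, replace the traces by their limiting means and let $N\to\infty$.
This gives a series $\chi(z)=z+O(t)$.
Since $X$ has law $\mu_+$, we have $\int P(\chi(z))\rmd\omega=\int P(x)\rmd\omega$ for all polynomials $P$.
These identities determine $\chi$.
Indeed, if two solutions first differ at some order by a continuous function $\xi$, then $\int P'(z)\xi(z)\sqrt{4-z^2}\,\rmd z=0$ for all $P$, so $\xi=0$.
Hence $\chi$ is the Taylor series of the map $z\mapsto x$ defined by (\ref{eq:kepler}).
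The order $N^2$ of Theorem \ref{thm:W2} becomes
\[
\sum_\map\frac{t^n\,\E[\tau(T)]}{|\aut(\map)|}=\frac14\int(x-z)^2\,\rmd\omega .
\]
The generating function of the mean total length $3n/2$ is $\frac t2\int x^3\rmd\omega$.
Together with $\int(x^2-tx^3)\rmd\omega=\int z^2\rmd\omega=1$ and Lemma \ref{lem:gs}, this gives the first formula in (\ref{eq:G}).
The second follows from $z\,\rmd\omega=\frac4{3\pi}\rmd(\sin^3\psi)$ by partial integration.

For a trace polynomial $f$ written in terms of $X$, let $f^+(x)=\sum_jx^j\,\partial f/\partial(\tr X^j)$, evaluated at the limiting means and at $N=\infty$.
Define $f^-(z)$ in the same way using $Z$.
The bound on cumulants shows that
\[
N^2\Cov(f,g)\longrightarrow\Gamma_+(f^+,g^+)=\Gamma_-(f^-,g^-).
\]
Apply (\ref{eq:dirichlet}) with $f=N^2a_k$, taking first $g=N\Tr P(X)$ and then $g=N\Tr P(Z)$.
At order $N^2$ we find
\[
\Gamma_+(P,a_{k-1}^+)=\int P'(x)\,(a_k^-)'(z)\,\rmd\omega,\qquad
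\Gamma_-(P,a_{k-1}^-)=\int P'(z)\,(a_k^+)'(x)\,\rmd\omega .
\]
By the uniqueness argument used for $\chi$, these identities determine the sequence $a_0^+=x^\ell$, $a_1^-$, $a_2^+$, $a_3^-,\dots$ up to constants.
Call its members $f_k$.
Comparison with (\ref{eq:Gamma}) shows that they are the Taylor series of the functions defined by
\[
\rmd f_k=-\frac\pi2\,\widetilde{f_{k-1}}\,\rmd\nu ,
\]
where $f_k$ is conjugated with respect to $\theta$ for even $k$ and with respect to $\psi$ for odd $k$.
By Lemma \ref{lem:psi} these functions are even, periodic and jointly analytic in $(\kappa,\theta)$ for $|\kappa|<1$.

For odd $k$, partial integration shows that the $j$-th cosine coefficient of $f_k$ is $j^{-1}\int\sin(j\psi)\,\widetilde{f_{k-1}}\,\rmd\nu$.
For even $k$ the same holds with $\theta$ in place of $\psi$.
Thus $\widetilde{f_k}=\varphi_k$, and $N^2\Cov(a_k,a_k)\to\frac14\int\varphi_{k-1}\varphi_k\,\rmd\nu$.
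Theorem \ref{thm:defect} now gives (\ref{eq:moments}).

The left-hand sides of (\ref{eq:G}) and (\ref{eq:moments}) have nonnegative coefficients, and the right-hand sides are analytic along $[0,t_*)$.
By Pringsheim's theorem the identities hold on that interval.
They extend to $t_*$ by monotone convergence on the left and by dominated convergence, using Lemma \ref{lem:psi}, on the right.
\end{proof}

The variable $\Delta$ is symmetric, and by Lemma \ref{lem:psi} the functions $\varphi_k$ grow at most exponentially in $k$.
So (\ref{eq:moments}) determines the law of the domain-wall energy.

Expanding (\ref{eq:G}) gives $\cG(t)=\frac{13}9t^2+O(t^4)$, which can be checked by hand.
The theta graph has weight $\frac16$ and $\E[E_0]=-\frac83$, while the dumbbell has weight $\frac12$ and $\E[E_0]=-2$.

\section{Large graph limits}\label{sec:large}

\subsection{Energy density}

\begin{theorem}\label{thm:energy}
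Let $\map_n$ be the random cubic planar map with $n$ vertices, and let $\psi$ be given by (\ref{eq:kepler}) with $\kappa=1$.
As $n\to\infty$ through even values,
\begin{equation}\label{eq:e0}
\frac{\E[E_0(\map_n)]}{n}\longrightarrow-\frac{3^{1/4}}{3\pi}\int_0^\pi\frac{(5-2\cos\theta)\sin^5\theta}{\sin\psi}\,\rmd\theta .
\end{equation}
\end{theorem}
\begin{proof}
We first show that the limit exists.
The dual triangulation, rooted at a uniform oriented edge, converges locally to the uniform infinite planar triangulation \cite{AS,Ste}.
The volume of the ball of radius $r$ in the latter, divided by $r^4$, is tight \cite{CLG17}.

We use the clustering of \cite{MPX}.
Fix $\beta>0$ and $r\geq3$, and give the vertices $u$ of the triangulation independent exponential variables $\delta_u$ of rate $\beta$.
Assign each vertex $v$ to the $u$ in the ball $B_r(v)$ that maximizes $\delta_u-d(u,v)$, where $d$ is the graph distance.
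Delete the edges whose endpoints are assigned to different vertices.

An edge at $v$ survives if two conditions hold on $B_{r+1}(v)$: all $\delta_u$ are smaller than $r-2$, and the two largest values of $\delta_u-d(u,v)$ differ by more than $2$.
By lack of memory the second condition fails with probability at most $2\beta$.
The root edge is therefore deleted with probability at most
\[
2\beta+\E\min\big(1,|B_{r+1}|\,e^{-\beta(r-2)}\big).
\]
This tends to zero when $n\to\infty$, $r\to\infty$ and $\beta\to0$, in that order.
It also bounds the change in the expected ground-state energy per edge, since $\E|J_e|=1$.

After the deletion every component lies in a ball of radius $r$.
Share the energy of each component equally among its edges and average over $J$ and $\delta$.
The expected energy per edge is then the mean of a bounded function of a ball of fixed radius around the root, so it converges.
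Hence $\E[E_0(\map_n)]/n$ has a limit, which we call $-e_0$.

Let $F(t)=\sum_\map t^n/|\aut(\map)|$.
In the appendix we show that $\partial_\kappa F''(t)$ and $\partial_\kappa\cG'(t)$ are continuous up to $\kappa=1$, where
\begin{equation}\label{eq:derivs}
t_*\,\partial_\kappa F''=16\cdot3^{-1/4},\qquad
\partial_\kappa\cG'=\frac{16}{3\pi}\int_0^\pi\frac{(5-2\cos\theta)\sin^5\theta}{\sin\psi}\,\rmd\theta .
\end{equation}
Since $\rmd t/\rmd\kappa$ vanishes at $\kappa=1$, the series $tF'''(t)$ diverges as $t\uparrow t_*$.
The ratio of the coefficients of $\cG''(t)$ and $tF'''(t)$ tends to $e_0$.
Therefore $e_0=\lim_{t\uparrow t_*}\cG''/(tF''')$, and this is the ratio of the two quantities in (\ref{eq:derivs}).
\end{proof}

Numerical quadrature gives $-0.899$ for the limit (\ref{eq:e0}).
There are $n/2+2$ spins, so the energy per spin is twice as large.

\subsection{Stiffness exponent}

\begin{theorem}\label{thm:stiff}
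For the critical annulus, $t=t_*$, we have as $\ell\to\infty$
\[
\E[(\Delta E)^2]\sim K\,\ell^{-1/3},\qquad\E[(\Delta E)^4]=O(\ell^{-2/3}).
\]
With $\Phi(u)=\sqrt{2/\pi}\int_0^\infty e^{-p^2/2}\sin(pu)\,\rmd p$, the constant is
\[
K=\frac{16\sqrt3\,(10/3)^{2/3}}{\pi(\sqrt3-1)^{1/3}}\int_0^\infty\!\!\int_0^\infty
\frac{\Phi(u)\Phi(v)}{(uv)^{2/3}}\,\log\frac{u^{5/3}+v^{5/3}}{|u^{5/3}-v^{5/3}|}\,\rmd u\,\rmd v\in(0,\infty).
\]
In particular $\ell^{1/6}\Delta E$ is tight, and none of its subsequential limits is identically zero.
\end{theorem}
\begin{proof}
At $\kappa=1$ we have $x=x_0(1-\gamma+\gamma\cos\theta)$, with $\gamma=\sqrt3-1$ and $x_0$ the value of $x$ at $\theta=0$.
The last factor is the characteristic function of a step with values in $\{-1,0,1\}$ and variance $\gamma$.
Let $S_\ell$ be the sum of $\ell$ independent such steps, and let $p_j$ be the probability that $S_\ell=j$.
Then
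\[
W_\ell=x_0^{2\ell}\sum_{j\geq1}jp_j^2\sim\frac{x_0^{2\ell}}{4\pi},\qquad
\varphi_0(\theta)=x_0^\ell\,\E\sin(|S_\ell|\theta),
\]
where the asymptotics come from the local central limit theorem.

Put $u=\theta\sqrt{\gamma\ell}$.
For fixed $u$, the central limit theorem gives $x_0^{-\ell}\varphi_0\to\Phi(u)$.
Summation by parts and the standard estimate $\sum_j|p_j-p_{j+1}|=O(\ell^{-1/2})$ \cite[Section 2.4]{LL} give
\[
|\varphi_0|\leq c_3\,x_0^\ell\min(1,u^{-1}).
\]

By Lemma \ref{lem:psi}, both operators in (\ref{eq:phi}) are dominated by a constant times $\ell^{-1/6}\mathsf K$, where
\[
\mathsf Kf(u):=\int_0^\infty\log\frac{u+v}{|u-v|}\,f(v)\,v^{-2/3}\,\rmd v .
\]
For $-\frac23<q<\frac43$ this operator maps $u^{-q}$ to a finite multiple of $u^{1/3-q}$.
Using $q=\frac13,\frac23,1$, we obtain
\[
|\varphi_1|\leq c_4\,x_0^\ell\,\ell^{-1/6}\min(1,u^{-2/3}),\qquad
|\varphi_2|\leq c_4\,x_0^\ell\,\ell^{-1/3}\min(1,u^{-1/3}).
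\]
Since $\min(1,u^{-1})\,u^{-2/3}$ is integrable, (\ref{eq:moments}) with $k=2$ gives the bound on the fourth moment.

The same estimates justify dominated convergence in the double integral (\ref{eq:moments}) with $k=1$.
For fixed $u$ and $v=\theta'\sqrt{\gamma\ell}$, Lemma \ref{lem:psi} gives
\[
\rmd\nu\sim\frac{2\cdot3^{1/4}}{\pi}\Big(\frac{10}3\Big)^{1/3}(\gamma\ell)^{-1/6}u^{-2/3}\,\rmd u,\qquad
\mathsf G(\psi,\psi')\to\frac12\log\frac{u^{5/3}+v^{5/3}}{|u^{5/3}-v^{5/3}|}.
\]
Inserting these into $\E[(\Delta E)^2]=2W_\ell^{-1}\int\varphi_0\varphi_1\,\rmd\nu$ yields the stated constant.
It is positive because $\Phi(u)=\sqrt{2/\pi}\,e^{-u^2/2}\int_0^ue^{p^2/2}\rmd p$ is positive.
Finally, the bound on the fourth moment implies that every subsequential limit of $\ell^{1/6}\Delta E$ has second moment $K$.
\end{proof}

\section{Discussion}

The exponent $1/6$ has a simple origin.
At criticality the eigenvalue density of the cubic model vanishes with exponent $3/2$ at its edge, whereas the semicircle vanishes with exponent $1/2$.
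The optimal transport between them is therefore singular, $\psi\asymp\theta^{5/3}$, and $\nu$ has mass of order $\theta^{1/3}$ on the scale $\theta\asymp\ell^{-1/2}$ probed by a boundary of length $\ell$.
Without frustration the two matrix models coincide, and a domain wall is a geodesic, with length of order $\ell^{1/2}$ \cite{AB}.

Our proofs depend on the randomness of the lattice and on the exponential law of the lengths, and they say nothing about the square lattice.
A heuristic comparison is possible if one treats the temperature as a coupling of gravitational dimension $1-\frac1{12}$ and applies the relation of Knizhnik, Polyakov and Zamolodchikov \cite{KPZ} for pure gravity.
This gives the flat exponent $-29/108\approx-0.269$.
It is close to the value $-0.2793(3)$ of \cite{KW}, but lies outside the quoted error, and we do not know whether the relation should apply to this quantity.

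Several questions remain open.
We have not proved that $\ell^{1/6}\Delta E$ converges in law, and we have not determined the number of edges in the domain wall.
Theorem \ref{thm:W2} also covers frustrated vertices of any density, and its dilute limit should describe minimal matchings of random points in the Brownian map.

\appendix
\section{Calculation of the energy density}

We prove (\ref{eq:derivs}).
The conjugate of $f=x^3/3$ is
\[
\widetilde f=R^{3/2}\big(2(\gamma^2+1)\sin\theta+2\gamma\sin2\theta+\tfrac23\sin3\theta\big),
\]
and therefore
\[
F''(t)=\Gamma_+(f,f)=R^3\big((\gamma^2+1)^2+2\gamma^2+\tfrac13\big).
\]
At $\kappa=1$ we have $R=\sqrt3$, $\gamma=\sqrt3-1$, $\partial_\kappa R=\frac23R$ and $\partial_\kappa\gamma=\gamma/\sqrt3$.
This gives $\partial_\kappa F''=32\sqrt3$, and the first identity follows from $t_*=\frac12\,3^{-3/4}$.

For every polynomial $P$ we have $\partial_t\int P(x)\rmd\omega=\Gamma_+(P,f)$.
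By (\ref{eq:Gamma}), the derivative of $x$ at fixed $z$ thus satisfies $\partial_tx\,\rmd\omega=\frac1{2\pi}\widetilde f\,|\rmd x|$.
Hence (\ref{eq:G}) implies
\[
\cG'(t)=\frac2\pi\int_0^\pi q\cos\psi\,\rmd\theta,\qquad
q:=R^2\sin^2\theta\,\big(2\gamma^2+\tfrac43+4\gamma\cos\theta+\tfrac83\cos^2\theta\big).
\]
At fixed $\theta$, (\ref{eq:kepler}) gives $\partial_\kappa\cos\psi=\sin^3\theta/(3\sin\psi)$.
This is bounded by Lemma \ref{lem:psi}, so we may differentiate under the integral up to $\kappa=1$.
At that point
\[
\partial_\kappa q=16\sin^2\theta\,(1-\cos\theta)+\frac{\rmd Q}{\rmd\theta},\qquad
Q:=\sin^3\theta\,\big(4+4\sqrt3+\tfrac83\cos\theta\big).
\]
The first term does not contribute, because $\int\cos\psi\,\rmd\omega=0$.
We integrate the second by parts, using $\rmd\psi/\rmd\theta=\sin^2\theta\,(1-\cos\theta)/\sin^2\psi$, and find
\[
\partial_\kappa\cG'=\frac2\pi\int_0^\pi\frac{\frac13q\sin^3\theta+Q\sin^2\theta\,(1-\cos\theta)}{\sin\psi}\,\rmd\theta .
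\]
The numerator simplifies to $\frac83(5-2\cos\theta)\sin^5\theta$, which is the second identity.

\end{document}
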